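\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\jap}[1]{\langle#1\rangle}
\newcommand{\dott}{\,\cdot\,}
\newcommand{\ind}[1]{\mathbf 1_{\{#1\}}}
\newcommand{\Heff}{H^{\mathrm{eff}}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\lsup}{\operatorname{lim\,sup}^{*}}

\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Nonconvex homogenization in dynamic random media]
{Homogenization of nonconvex Hamilton--Jacobi equations in one-dimensional dynamic random media}
\author{Claude}
\date{Autonomous unpublished manuscript}


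\begin{abstract}
We consider Hamilton--Jacobi equations in one space dimension whose coefficients are stationary and ergodic in time and space. The Hamiltonian has superlinear power growth but need not be convex, and the diffusion may degenerate or vanish.

We prove that these equations homogenize almost surely. No mixing is assumed. The same holds for weakly coupled systems.

The derivative of a solution solves a multilane traffic model. The order preservation and $L^1$ stability of this model take the place of convexity and of uniform Lipschitz bounds, neither of which is available.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The Hamilton--Jacobi equation in a rapidly varying random medium is
\begin{equation}\label{eq:hj}
  u^\eps_t+H\Bigl(u^\eps_x,\frac t\eps,\frac x\eps\Bigr)
  =\eps\,a\Bigl(\frac t\eps,\frac x\eps\Bigr)u^\eps_{xx},
\end{equation}
where $H$ and $a\ge0$ are stationary ergodic random fields. The equation is said to homogenize if, almost surely, $u^\eps$ converges as $\eps\to0$ to the solution of a deterministic equation $u_t+\Heff(u_x)=0$.

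For Hamiltonians that are convex in the gradient, homogenization is known in every dimension. See \cite{Sou,RT,LS,KRV} for media that do not depend on time, and \cite{KV,Schwab,JST} for media that do. Without convexity it can fail in two space dimensions \cite{Zil,FFZ}. In one space dimension it does hold for nonconvex Hamiltonians in time-independent media. This is due to Armstrong, Tran and Yu \cite{ATY} and Gao \cite{Gao} when $a=0$, and to Davini, Kosygina and Yilmaz \cite{DKY,KY,Dav} when $a>0$. Their proofs use that the cell problem is an ordinary differential equation, which it is not once the medium changes in time. To our knowledge, the case of one space dimension and a general time-dependent medium has remained open.

In this paper we show that \eqref{eq:hj} homogenizes in this case too. More precisely, we treat the weakly coupled system
\begin{equation}\label{eq:eps}
  \partial_tu^\eps_i+H_i\Bigl(\partial_xu^\eps_i,\frac t\eps,\frac x\eps\Bigr)
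  +\frac1\eps\sum_{j=1}^Nk_{ij}(u^\eps_i-u^\eps_j)
  =\eps\,a\Bigl(\frac t\eps,\frac x\eps\Bigr)\partial_x^2u^\eps_i,
\end{equation}
for $i=1,\dots,N$, with constant rates $k_{ij}\ge0$. For $N=1$ this is \eqref{eq:hj}. The Hamiltonians grow like $\abs p^q$ for some $q>1$, and the precise assumptions are in \eqref{eq:ass}. Theorem~\ref{thm:main} states that almost surely, for all uniformly continuous initial data,
\begin{equation*}
  u^\eps_i\to u\quad\text{locally uniformly},\qquad u_t+\Heff(u_x)=0,
\end{equation*}
with $\Heff$ continuous and deterministic. We assume nothing about the shape of $H_i$, and nothing beyond ergodicity about the law of the medium. For $N\ge2$ the result appears to be new even in time-independent media.

Our starting point is an observation of Holden and Risebro \cite{HR} on multilane traffic. If lane changes conserve vehicles and depend monotonically on the densities, then the whole system preserves order, just as a scalar conservation law does. By the Crandall--Tartar lemma \cite{CT} it is then $L^1$ stable, however strong the coupling is. For $\eps=1$ the derivatives $v_i=\partial_xu_i$ solve a system of this kind,
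\begin{equation}\label{eq:lanes}
  \partial_tv_i+\partial_x\bigl(H_i(v_i,t,x)-a\,\partial_xv_i\bigr)=\sum_{j}k_{ij}(v_j-v_i).
\end{equation}
We therefore call $i$ a lane and $v_i$ a density, although $v_i$ may have either sign.

This structure overcomes two difficulties. First, the densities are not bounded uniformly in time, even for convex Hamiltonians \cite{KKS}, so there is no uniform speed of propagation. We trap the densities between two stationary solutions with finite $q$th moments, and the $L^1$ estimate then gives a finite speed up to a small error. Second, without convexity there is no subadditive quantity to which an ergodic theorem could be applied. For a given density $\theta$ we instead choose an almost narrowest ordered pair of stationary solutions whose mean densities enclose $\theta$. On large scales, every solution trapped between the two satisfies, up to a small error, a \emph{linear} equation.

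Several ingredients have earlier counterparts. The linear interpolation of the flux across a gap in the set of equilibrium densities comes from the work of Rezakhanlou \cite{Rez} and of Bahadoran, Guiol, Ravishankar and Saada \cite{BGRS1,BGRS2} on attractive particle systems. Gaps between correctors are also central in \cite{DKY,KY}. Correctors on an enlarged probability space appear in \cite{CS}, and stationary solutions of randomly forced conservation laws are built by time averaging in \cite{DDGLR}. For the reduction to affine data, see \cite{DK}. Weakly coupled systems have been homogenized in the periodic case \cite{MT} and in the convex case \cite{Feh}. For a class of nonconvex equations with finite range of dependence, see \cite{DSZ}.

We proceed as follows. Section~\ref{sec:lanes} contains the deterministic estimates. In Section~\ref{sec:stat} we extend them to unbounded random densities and construct stationary solutions. The limit $\eps\to0$ is taken in Section~\ref{sec:limit}. Each section ends with an example.

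\section{The Hamilton--Jacobi system as a multilane model}\label{sec:lanes}

Let $k_{ij}$ be the rates of an irreducible Markov chain on $\{1,\dots,N\}$ with invariant distribution $\pi$. For $u\in\R^N$ we write
\begin{equation*}
  (Ku)_i=\sum_jk_{ij}(u_i-u_j),\qquad \bar u=\sum_i\pi_iu_i,\qquad \abs u=\max_i\abs{u_i}.
\end{equation*}
Then $\overline{Ku}=0$ and $\abs{e^{-tK}u}\le\abs u$ for $t\ge0$, and $e^{-tK}u\to(\bar u,\dots,\bar u)$ as $t\to\infty$. Inequalities and maxima of vectors are taken lane by lane. A scalar is identified with the vector that has this value in every lane. We set $\jap x=\sqrt{1+x^2}$.

Fix $q>1$ and $\Lambda\ge1$. A \emph{medium} is a collection $\omega=(H_1,\dots,H_N,a)$ of locally Lipschitz functions $H_i(p,t,x)$ and $a(t,x)$ such that
\begin{subequations}\label{eq:ass}
\begin{gather}
  \Lambda^{-1}\abs p^q-\Lambda\le H_i\le\Lambda(1+\abs p^q),\label{eq:growth}\\
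  \abs{\partial_pH_i}\le\Lambda(1+\abs p^{q-1}),\qquad
  \abs{\partial_tH_i}+\abs{\partial_xH_i}\le\Lambda(1+\abs p^q),\label{eq:Hlip}\\
  a=\sigma^2,\qquad \abs\sigma+\abs{\sigma_t}+\abs{\sigma_x}\le\Lambda,\qquad
  \abs{a_t}\le\Lambda a.\label{eq:a}
\end{gather}
\end{subequations}
After increasing $\Lambda$, the last condition holds if $a$ is bounded away from zero, or if $a$ is independent of $t$, and in particular if $a=0$. The set $\Omega$ of all media is compact under locally uniform convergence. Unless we say otherwise, $C$ is a constant that depends only on $q$, $\Lambda$ and $K$.

Until Section~\ref{sec:limit} we take $\eps=1$ and study
\begin{equation}\label{eq:sys}
  \partial_tu_i+H_i(\partial_xu_i,t,x)+(Ku)_i=a(t,x)\,\partial_x^2u_i,\qquad i=1,\dots,N.
\end{equation}

\begin{definition}
A \emph{solution} on a time interval $I$ is a continuous viscosity solution $u\colon I\times\R\to\R^N$ of \eqref{eq:sys} such that $\abs u/\jap x$ is bounded on $J\times\R$ for every compact $J\subset I$. Sub- and supersolutions are upper and lower semicontinuous, respectively, and have the same growth.

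A solution is \emph{conservative} if $u_x\in L^q_\loc(I\times\R)$ and \eqref{eq:sys} holds in the sense of distributions, with $au_{xx}=(au_x)_x-a_xu_x$.

We write $u\preceq\tilde u$ if every component of $\tilde u-u$ is nondecreasing in $x$.
\end{definition}

Thus $\preceq$ is the order of the densities. Adding $e^{-tK}\xi$, with $\xi\in\R^N$, to a solution gives a solution with the same density. We begin with a standard comparison principle.

\begin{lemma}\label{lem:comp}
Let $u$ be a subsolution and $w$ a supersolution on $[s,\infty)$, with $u\le w$ at $t=s$. Assume that one of them is continuous, and Lipschitz in $x$ locally uniformly in $t$. Then $u\le w$.
\end{lemma}

\begin{proof}
Suppose that $w$ is the Lipschitz one, and work on $[s,T]$. Let $\psi(y)=L\log(1+e^y)$, so that $0\le\psi''\le\psi'\le L$. By \eqref{eq:Hlip}, the function $w^R=w+\psi(\jap x-R+b(t-s))$ is a supersolution for some $b$ independent of $R$. If $L$ is large, then $u-w^R\to-\infty$ as $\abs x\to\infty$.

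The usual doubling of variables \cite{CIL}, with the maximum taken over the lanes as well, now gives $u\le w^R$. Indeed, the coupling term has a favorable sign at the maximum, $\sigma$ is Lipschitz, and the gradients of the test functions stay bounded because $w^R$ is Lipschitz in $x$. Let $R\to\infty$. The other case is symmetric.
\end{proof}

\begin{lemma}\label{lem:barrier}
Let $u$ be a solution on $[s,\infty)$, and let $y\in\R$ be such that $\abs{u(s,x)-u(s,y)}\le\eta+L\abs{x-y}$ for all $x$. Then for $0<\rho\le1$ and $t\ge s$,
\begin{equation}\label{eq:barrier}
  \bigl|u(t,x)-e^{-(t-s)K}u(s,y)\bigr|
  \le\eta+L(\rho+\abs{x-y})+C\Bigl(1+L^q+\frac L\rho\Bigr)(t-s).
\end{equation}
If moreover $\eta=0$ and $u$ is conservative, then
\begin{equation}\label{eq:energy}
  \int_s^{s+T}\!\!\int_y^{y+1}\abs{u_x}^q\,dxdt\le C(1+T)(1+L^q).
\end{equation}
\end{lemma}

\begin{proof}
Take $s=y=0$. To get \eqref{eq:barrier}, compare $u$ with the smooth super- and subsolutions
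\begin{equation*}
  e^{-tK}u(0,0)\pm\Bigl(\eta+L\sqrt{\rho^2+x^2}+C(1+L^q+L/\rho)t\Bigr).
\end{equation*}
Next, let $0\le\psi\le1$ be smooth and supported in $(-2,2)$, with $\psi=1$ on $[0,1]$ and $\abs{\psi'}\le C\psi^{1/q}$. Averaging the equations over the lanes gives
\begin{equation*}
  \int_0^T\!\!\int\sum_i\pi_iH_i\,\psi\,dxdt
  =\int\bigl(\bar u(0,x)-\bar u(T,x)\bigr)\psi\,dx-\int_0^T\!\!\int\bar u_x(a\psi)_x\,dxdt.
\end{equation*}
Now \eqref{eq:energy} follows from \eqref{eq:growth}, \eqref{eq:barrier} and Young's inequality.
\end{proof}

The next lemma is a weighted version of the $L^1$ estimate in \cite{HR}. It uses only order and conservation. Set
\begin{equation*}
  \varphi_R(x)=e^{-\jap{x/R}},\qquad M_r=\Lambda(1+r^{q-1}).
\end{equation*}
By \eqref{eq:ass}, for $r\ge1$ and $\abs p,\abs{\tilde p}\le G$ we have
\begin{equation}\label{eq:split}
  \abs{H_i(p,t,x)-H_i(\tilde p,t,x)}\le M_r\abs{p-\tilde p}+4\Lambda G^q\ind{G>r}.
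\end{equation}

\begin{lemma}\label{lem:L1}
Let $u,\tilde u,\hat u$ be conservative solutions on $[0,\infty)$ with locally absolutely continuous data $g,\tilde g,\hat g$, where $\hat g'=\max\{g',\tilde g'\}$ and $\hat g(0)=g(0)$. Assume that $u\preceq\hat u$ and $\tilde u\preceq\hat u$, and that $\abs{u_x},\abs{\tilde u_x},\abs{\hat u_x}\le G(t,x)$. If $r,R\ge1$ and $M_rT\le2R$, then
\begin{multline}\label{eq:L1}
  \sup_{t\le T,\,\abs x\le R}\abs{u-\tilde u}
  +\operatorname*{ess\,sup}_{t\le T}\int\abs{u_x-\tilde u_x}\varphi_R\,dx\\
  \le C\Bigl(\abs{g(0)-\tilde g(0)}+\int\abs{g'-\tilde g'}\varphi_R\,dx
  +\frac1R\int_0^T\!\!\int G^q\ind{G>r}\varphi_R\,dxdt\Bigr).
\end{multline}
\end{lemma}

\begin{proof}
We may assume that the right-hand side is finite. By the triangle inequality it suffices to estimate $w=\hat u-u$ and $w=\hat u-\tilde u$, both of which are nondecreasing in $x$. Put
\begin{equation*}
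  V(t)=-\int\bar w\,\varphi_R'\,dx=\int\varphi_R\,d_x\bar w,\qquad
  F(t)=\frac1R\int G^q\ind{G>r}\varphi_R\,dx.
\end{equation*}
Let $\psi$ be either $-\varphi_R'$ or $\varphi_R/\int\varphi_R$. In both cases $\abs\psi+\abs{(a\psi)_x}\le C\varphi_R/R$. Since $w$ is monotone and of linear growth, $\psi$ is an admissible test function in the equation for $w$. By \eqref{eq:split}, the vector $Y(t)=\int w\psi\,dx$ satisfies
\begin{equation*}
  \abs{Y'+KY}\le C\Bigl(\frac{M_r}RV+F\Bigr).
\end{equation*}

For $\psi=-\varphi_R'$ we have $\bar Y=V$, and the coupling drops out of the lane average. Gronwall's inequality gives $V(t)\le C(V(0)+\int_0^TF\,dt)$.

For $\psi=\varphi_R/\int\varphi_R$, Duhamel's formula then gives
\begin{equation*}
  \abs{Y(t)}\le\abs{Y(0)}+C\Bigl(V(0)+\int_0^TF\,dt\Bigr).
\end{equation*}
This $\psi$ satisfies $\int_{\abs x>\abs\xi}\psi\,dx\le C\varphi_R(\xi)$, and $\varphi_R\ge1/C$ on $[-R,R]$. Hence $\abs{w(t,x)-Y(t)}\le CV(t)$ for $\abs x\le R$. Using this at time $0$ and at time $t$ we obtain \eqref{eq:L1}.
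\end{proof}

\begin{theorem}\label{thm:lip}
For every medium and every Lipschitz $g\colon\R\to\R^N$ there is a unique solution $Sg$ on $[0,\infty)$ with data $g$. It is conservative, and it is Lipschitz in $x$ locally uniformly in $t$. Furthermore,
\begin{equation}\label{eq:order}
  g\preceq\tilde g\quad\text{implies}\quad Sg\preceq S\tilde g.
\end{equation}
\end{theorem}

\begin{proof}
Once a Lipschitz solution exists, uniqueness follows from Lemma~\ref{lem:comp}.

Assume first that $g'\in W^{1,\infty}$. Mollify $g$, $H_i$ and $a$ at scale $\nu$, and add $\nu$ to $a$. This preserves \eqref{eq:growth}, \eqref{eq:Hlip} and $\abs{a_t}\le\Lambda a$, with a larger $\Lambda$. The system \eqref{eq:lanes} is now uniformly parabolic. It has a smooth solution $v$ with bounded derivatives for as long as $v$ stays bounded. The fluxes $h_i=H_i(v_i,t,x)-a\partial_xv_i$ satisfy
\begin{equation*}
  \partial_th_i+\partial_pH_i\,\partial_xh_i-a\partial_x^2h_i
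  =\partial_tH_i-\partial_pH_i\,(Kv)_i-a_t\partial_xv_i+(K(av_x))_i.
\end{equation*}
Evaluating $h_i$ along a sequence of points where $\abs{v_i}$ tends to its supremum and $\partial_xv_i\to0$, we find that $\norm{v(t)}_\infty^q\le C(1+\norm{h(t)}_\infty)$. Since $a\partial_xv_i=H_i-h_i$, the right-hand side above is bounded by $C(1+\norm{h(t)}_\infty)$. By the maximum principle and Gronwall's inequality, $h$, $v$ and $av_x$ are bounded on bounded time intervals, uniformly in $\nu$. Define $u$ by $u_t+Ku=-h$ and $u(0)=g$. Then $u_x=v$, and $u$ solves the regularized version of \eqref{eq:sys}.

The difference $d$ of two solutions of \eqref{eq:lanes} satisfies
\begin{equation*}
  \partial_td_i+\partial_x(\beta_id_i)-\partial_x(a\partial_xd_i)=\sum_jk_{ij}(d_j-d_i),
\end{equation*}
where $\beta_i$ and $\partial_x\beta_i$ are bounded. As in \cite{HR}, the source in each lane is nondecreasing in the densities of the other lanes. Hence $d\ge0$ is preserved.

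Let $\nu\to0$. By the Arzel\`a--Ascoli theorem and the stability of viscosity solutions we obtain a locally Lipschitz solution $u=Sg$ with $u_x$ bounded on bounded time intervals, and \eqref{eq:order} holds.

We check that $u$ is conservative. The distribution $(au_x)_x-a_xu_x$ is a weak limit of bounded functions. It is therefore a bounded function, $au_x$ is Lipschitz in $x$, and this function vanishes a.e.\ on $\{a=0\}$. On the open set $\{a>0\}$ the densities converge locally uniformly, so \eqref{eq:sys} holds a.e.\ there. Finally, let $z$ be a point where $a(z)=0$ and $u$ is differentiable. The functions $(u(z+\rho\dott)-u(z))/\rho$ solve equations whose diffusion coefficient is locally $O(\rho)$. Letting $\rho\to0$ and using stability, we get $\partial_tu_i+H_i+(Ku)_i=0$ at $z$. Thus \eqref{eq:sys} holds a.e., and so in the sense of distributions.

Now let $g$ be merely $L$-Lipschitz, and let $g^n$ be mollifications of $g$. Since $-Lx\preceq g^n\preceq Lx$, the densities of $Sg^n$ are bounded on bounded time intervals, uniformly in $n$. By Lemma~\ref{lem:comp}, $Sg^n$ converges uniformly. By Lemma~\ref{lem:L1}, with $G$ constant and $r\ge G$, the densities converge in $L^1_\loc$. All the assertions pass to the limit.
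\end{proof}

By uniform approximation and Lemma~\ref{lem:comp}, uniformly continuous data also generate unique solutions, and $\sup\abs{Sg-S\tilde g}\le\sup\abs{g-\tilde g}$.

\subsection{An example}\label{subsec:ex}
Take $a=0$ or $a=1$, and
\begin{equation}\label{eq:well}
  H_i(p,t,x)=b_i(t,x)(p^2-1)^2+W_i(t,x),
\end{equation}
where $b_i$ and $W_i$ are bounded and Lipschitz, and $b_i\ge1$. Then \eqref{eq:ass} holds with $q=4$. For $N=2$ and $k_{12}=k_{21}=1$, the system \eqref{eq:lanes} describes two lanes with nonconvex fluxes, where the flow from the first lane to the second is $v_1-v_2$.

\section{Stationary solutions}\label{sec:stat}

The Lipschitz bound in Theorem~\ref{thm:lip} grows with time, so we must allow stationary solutions to have unbounded densities. For a function $\Gamma\ge0$ on $\R$, let $\Gamma^*(x)$ be the supremum of its averages over the closed intervals that contain $x$. If $\Gamma$ is a stationary random field, the maximal ergodic inequality reads
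\begin{equation}\label{eq:max}
  \E\,\Gamma^*(0)^q\le C\,\E\int_0^1\Gamma^q\,dx.
\end{equation}

\begin{theorem}\label{thm:unb}
Let $(\omega,\Gamma)$ be random, with a law that is invariant under shifts in $x$, and assume that $\E\int_0^1\Gamma^q\,dx<\infty$. Then the following holds almost surely. Every locally absolutely continuous $g$ with $\abs{g'}\le\Gamma$ generates a unique solution $Sg$. This solution is conservative, and \eqref{eq:order} holds for such data. Subsolutions with data below $g$ lie below $Sg$, and supersolutions with data above $g$ lie above $Sg$.
\end{theorem}

\begin{proof}
For $n\ge0$, let $v^{\pm,n}$ be the density of the solution with data $\pm\int_0^x\min\{\Gamma^*,n\}\,dy$. By \eqref{eq:order}, $v^{+,n}$ increases and $v^{-,n}$ decreases with $n$. The field $G=\sup_{n,\pm}\abs{v^{\pm,n}}$ is stationary in $x$. From \eqref{eq:energy} with $L=\Gamma^{**}(0)$, Fatou's lemma and \eqref{eq:max} we get
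\begin{equation*}
  \E\int_0^T\!\!\int_0^1G^q\,dxdt<\infty\qquad\text{for all }T.
\end{equation*}
By \eqref{eq:order}, $G$ bounds the density of every solution whose data are Lipschitz with derivative bounded by $\Gamma^*$.

For integers $T,r\ge1$ and $R=M_rT$, the expectation of the last term in \eqref{eq:L1} tends to zero as $r\to\infty$. Hence, almost surely, its lower limit as $r\to\infty$ is zero for every $T$. Also, almost surely, $\Gamma^*(0)<\infty$ and $\int\Gamma^*\varphi_R\,dx<\infty$ for all $R$. Fix such a realization.

Call a sequence of Lipschitz functions $g^n$ an approximation of $g$ if $\abs{g^n_x}\le\Gamma^*$, $g^n_x\to g'$ a.e., and $g^n(0)\to g(0)$. Apply Lemma~\ref{lem:L1} to $Sg^n$ and $Sg^l$. Let first $n,l\to\infty$, and then $r\to\infty$ along a suitable sequence. It follows that $Sg^n$ converges locally uniformly and that the densities converge in $L^1_\loc$. Since they are dominated by $G$, they converge in $L^q_\loc$. The limit $Sg$ therefore solves \eqref{eq:sys} both in the viscosity sense and in the sense of distributions. It does not depend on the approximation, because two approximations can be interlaced. Approximating by truncation of $g'$ at $\pm n$, we obtain \eqref{eq:order}.

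For $n\ge\Gamma^*(0)$, consider also the $n$-Lipschitz functions
\begin{equation*}
  g^{+,n}(x)=\sup_y\bigl(g(y)-n\abs{x-y}\bigr),\qquad
  g^{-,n}(x)=\inf_y\bigl(g(y)+n\abs{x-y}\bigr).
\end{equation*}
They equal $g$ on $\{\Gamma^*\le n\}$, so both sequences are approximations of $g$. They are monotone in $n$, and $g^{-,n}\le g\le g^{+,n}$. Lemma~\ref{lem:comp} now gives the linear growth of $Sg$ and the comparison statement, and the latter implies uniqueness.
\end{proof}

From now on $\PP$ is a probability measure on $\Omega$ that is invariant and ergodic under the shifts $\tau_z$, $z=(s,y)\in\R^2$, of the variables $(t,x)$. Let $\X$ be the Polish space of continuous functions $u\colon\R^2\to\R^N$ with $u(0,0)=0$. The formula
\begin{equation*}
  (\tau_zu)(t,x)=u(s+t,y+x)-e^{-tK}u(s,y)
\end{equation*}
defines a continuous action of $\R^2$ on $\X$. It maps solutions in the medium $\omega$ to solutions in the medium $\tau_z\omega$. When we shift a solution that is only given on $[t_0,\infty)$, we first extend it to $t<t_0$ by $e^{-(t-t_0)K}u(t_0,x)$.

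\begin{definition}\label{def:chain}
A \emph{chain} is an invariant and ergodic law of $(\omega,U^1,\dots,U^n)\in\Omega\times\X^n$ with the following properties. The medium $\omega$ has law $\PP$. Almost surely, $U^1\preceq\dots\preceq U^n$ are solutions on $\R$, and each $U^l(0,\dott)$ is locally absolutely continuous. Finally, $\E\int_0^1\abs{U^l_x(0,x)}^q\,dx<\infty$.

A member $U$ of a chain is called a \emph{corrector}. Its mean density and mean flux are
\begin{equation*}
  c(U)=\E\,\bar U(0,1),\qquad j(U)=-\E\,\bar U(1,0).
\end{equation*}
\end{definition}

We shall use three general facts.
\begin{itemize}
\item If an invariant law has all these properties except ergodicity, then almost every ergodic component is a chain. Almost every component also inherits any given marginal that is already ergodic.
\item A statement about $\omega$ alone that holds almost surely under a chain holds $\PP$-almost surely.
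\item If $F$ is integrable, then almost surely the functions $z\mapsto F\circ\tau_{z/\eps}$ converge weakly in $L^1_\loc(\R^2)$ to $\E F$. This is the ergodic theorem, see \cite[Section 7.1]{JKO}.
\end{itemize}

Given a chain with first member $U^-$ and last member $U^+$, we call $u$ \emph{trapped} if $U^-\preceq u\preceq U^+$ wherever $u$ is defined. Set
\begin{equation*}
  G=\max_\pm\abs{U^\pm_x},\qquad
  m=\max_\pm\sup_{x\ne0}\frac{\abs{U^\pm(0,x)}}{\abs x},\qquad m_z=m\circ\tau_z.
\end{equation*}
The field $G$ is stationary with $\E G^q<\infty$, and $\E m^q<\infty$ by \eqref{eq:max}. By \eqref{eq:barrier}, a trapped solution on $[s,\infty)$ satisfies, with $z=(s,y)$,
\begin{equation}\label{eq:trap}
  \bigl|u(t,x)-e^{-(t-s)K}u(z)\bigr|\le m_z(1+\abs{x-y})+C(1+m_z^q)(t-s).
\end{equation}
In particular, $j(U)$ is well defined.

\begin{lemma}\label{lem:chain}
Every chain has the following properties.
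\begin{enumerate}
\item[(i)] Almost surely, its members are conservative. Data given at an integer time, and lying between two members in the order $\preceq$, generate a conservative solution that stays between these members.
\item[(ii)] $\E\,U_i(0,1)=c(U)$ for every member $U$ and every lane $i$.
\item[(iii)] For every $\delta>0$ there is an $M$, depending on the chain only through the law of $G$, such that any two members $U\preceq V$ satisfy
\begin{equation}\label{eq:flux}
  \abs{j(V)-j(U)}\le M\bigl(c(V)-c(U)\bigr)+\delta.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), apply Theorem~\ref{thm:unb} at each integer time $s$, with $\Gamma=G(s,\dott)$. By uniqueness, each member is the solution generated by its own values at time $s$.

For (ii), let $\xi=\E\,U(0,1)\in\R^N$. The field $x\mapsto U(1,x)-e^{-K}U(0,x)$ is stationary, and it is integrable by \eqref{eq:trap}. Equating its means at $x=0$ and $x=1$ gives $\xi=e^{-K}\xi$. Thus all components of $\xi$ are equal.

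For (iii), test the equation for $\bar V-\bar U$ on $0\le t\le1$ with a fixed $\psi\in C^\infty_c(\R)$ of integral one, and take expectations. By \eqref{eq:split},
\begin{equation*}
  \abs{j(V)-j(U)}\le CM_r\bigl(c(V)-c(U)\bigr)+C\,\E\,G^q\ind{G>r}.
\end{equation*}
Choose $r$ large.
\end{proof}

\begin{lemma}\label{lem:exist}
For every $L>0$ there is a chain $U^-\preceq U^+$ with $c(U^-)\le-L$ and $c(U^+)\ge L$.
\end{lemma}

\begin{proof}
We use the same construction twice. In the first round there is no corrector yet, and we put $u=S(-Lx)$ and $\theta=-L$. In the second round we are given a corrector $U^-$ with $c(U^-)\le-L$, and we put
\begin{equation*}
  u=S\bigl(U^-(0,x)+(L-c(U^-))x\bigr),\qquad\theta=L.
\end{equation*}
Here $u$ exists and $U^-\preceq u$, by Theorem~\ref{thm:unb}. Let $s$ be independent and uniform on $[0,T]$. Let $\mu_T$ be the law of $\tau_{(s,0)}(\omega,U^-,u)$, with $U^-$ omitted in the first round. This law is invariant under shifts in $x$.

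We claim that $\mu_T$ has a weak limit point as $T\to\infty$. Fix an integer $n\ge0$ and condition on the event $s\ge n$, whose probability tends to one. Let $g_T=u(s-n,\dott)-u(s-n,0)$. By \eqref{eq:energy} and \eqref{eq:max}, the quantities
\begin{equation}\label{eq:moment}
  \E\int_0^1\abs{g_T'}^q\,dx\qquad\text{and}\qquad
  \E\sup_{x\ne0}\frac{\abs{g_T(x)}^q}{\abs x^q}
\end{equation}
stay bounded as $T\to\infty$. By Skorokhod's theorem we may assume, along a subsequence, that the following holds almost surely: the shifted media converge, $g_T\to g$ locally uniformly, and $\abs{g_T(x)}/\abs x$ is bounded uniformly in $x$ and $T$. The limiting medium and $g'$ are jointly stationary in $x$, and $g'$ has a finite $q$th moment. Thus Theorem~\ref{thm:unb} applies to $g$, as it does to each $g_T$.

By \eqref{eq:barrier}, the solutions with data $g_T$ at time $-n$ have uniformly linear growth, and their upper and lower half-relaxed limits both take the initial value $g$. These limits are a subsolution and a supersolution. By Theorem~\ref{thm:unb} both equal the solution with data $g$, so the convergence is locally uniform on $[-n,\infty)\times\R$. A diagonal argument in $n$ proves the claim. It also shows that, under the limit law $\mu$, the last coordinate is a solution on $\R$ with the moment bound of Definition~\ref{def:chain}.

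Being a limit of time averages, $\mu$ is invariant. The relation $U^-\preceq u$ is closed, so it passes to the limit. For each $t$, the field $\bar u(t,x)-\bar u(0,x)$ is integrable and stationary in $x$. Hence $\bar u(0,1)$ has mean $\theta$ under $\mu_T$. Since $q>1$, the bound \eqref{eq:moment} shows that the same is true under $\mu$. Choose an ergodic component of $\mu$ with mean density at most $\theta$ in the first round, and at least $\theta$ in the second.
\end{proof}

\begin{lemma}\label{lem:large}
For every chain the following holds almost surely.
\begin{enumerate}
\item[(i)] Let $s\in\R$, and let $u_\eps$ be trapped solutions on $[s/\eps,\infty)$. Assume that the functions $u^\eps=\eps u_\eps(\dott/\eps)$ are locally bounded, uniformly in $\eps$. Then every sequence $\eps\to0$ has a subsequence along which all lanes of $u^\eps$ converge to one Lipschitz function, locally uniformly in $\{t>s\}$.
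\item[(ii)] Every member $U$ satisfies
\begin{equation*}
  \sup_{\abs t,\abs x\le R}\abs{U(t,x)-U(t,0)-c(U)x}=o(R)\qquad\text{as }R\to\infty.
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $m_*$ so that $m\le m_*$ has positive probability, and call $z$ good if $m_z\le m_*$. By the ergodic theorem, for every open rectangle $Q$ the set $Q/\eps$ contains a good point once $\eps$ is small.

Let $t_0-3\rho>s$, and pick a good $z$ with $\eps z\in(t_0-3\rho,t_0-2\rho)\times(x_0-\rho,x_0+\rho)$. We use \eqref{eq:trap} and the convergence of $e^{-tK}$ as $t\to\infty$. They give
\begin{equation*}
  \abs{u^\eps_i(t,x)-\bar u^\eps(\eps z)}\le C(1+m_*^q)\rho+o(1),
\end{equation*}
uniformly in $i$ and in $\abs{t-t_0},\abs{x-x_0}\le\rho$. The Arzel\`a--Ascoli argument now yields (i).

For (ii), let $\eps=1/R$ and pick a good $z=(s,y)$ with $\eps z\in(-3,-2)\times(-1,1)$. By \eqref{eq:trap}, part (i) applies on $\{t>-2\}$ to $u_\eps=U-e^{-(t-s)K}U(z)$. By the ergodic theorem and Lemma~\ref{lem:chain}(ii), every limit has $x$-derivative $c(U)$.
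\end{proof}

\subsection{An example}
The mean densities of correctors can leave gaps. Let $N=1$, $a=0$ and $H=p^2-W(x)$, where $W>0$ is bounded,  Lipschitz, stationary and ergodic, with $\inf_xW=0$. Then $U^\pm=\pm\int_0^x\sqrt W\,dy$ form a chain.

A corrector $U$ between them satisfies $0\le U_t\le W$. For each $x$, the difference $U(t,x)-U(t,0)$ is bounded in $t$, so $U(t,0)/t\to0$. Hence $\E U_t=0$, which forces $U_t=0$ and $\abs{U_x}=\sqrt W$. As $W>0$, a viscosity solution of this equation has no local minimum. Thus $U_x$ changes sign at most once, and by stationarity it never does. So $U$ is one of $U^\pm$.

\section{Rapid oscillations --- the homogenized limit}\label{sec:limit}

We return to \eqref{eq:eps}. Its solutions are the rescalings $\eps u(t/\eps,x/\eps)$ of the solutions of \eqref{eq:sys}. For $s\in\R$ put $s_\eps=\eps\lfloor s/\eps\rfloor$, and let $S^\eps_sg$ be the solution of \eqref{eq:eps} with data $g$ at time $s_\eps$. If $g$ is scalar and $L$-Lipschitz, then \eqref{eq:barrier} gives
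\begin{equation}\label{eq:init}
  \abs{S^\eps_sg(t,x)-g(x)}\le L\eps+C(1+L^q)(t-s_\eps).
\end{equation}
We write $\lsup w^\eps(z)$ for the upper limit of $w^\eps(z')$ as $\eps\to0$ and $z'\to z$.

For a corrector $U$, define $U^\eps(x)=\eps U(s_\eps/\eps,x/\eps)-\eps U(s_\eps/\eps,0)$. By Lemma~\ref{lem:large}(ii), almost surely and for all $s$,
\begin{equation}\label{eq:weighted}
  \sup_x\frac{\abs{U^\eps(x)-c(U)x}}{\jap x}\to0.
\end{equation}
Let $\mathcal G_L$ be the set of $g\in C^1(\R)$ such that $\abs{g'}\le L$ and $g'$ has limits at $\pm\infty$. Our first lemma replaces finite speed of propagation.

\begin{lemma}\label{lem:local}
For all $L,\delta>0$ there is an $M$ such that the following holds $\PP$-almost surely. For all $g,\tilde g\in\mathcal G_L$, all $s,y\in\R$ and all $T>0$,
\begin{multline}\label{eq:local}
  \lsup\abs{S^\eps_sg-S^\eps_s\tilde g}(s+T,y)\\
  \le C\Bigl(\abs{g(y)-\tilde g(y)}+\int\abs{g'-\tilde g'}(x)\,\varphi_{MT}(x-y)\,dx\Bigr)+\delta T.
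\end{multline}
The constant $C$ does not depend on $L$ or $\delta$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:exist} there is a chain $U^-\preceq U^+$ whose mean densities satisfy $c_-\le-L-1$ and $c_+\ge L+1$. For $f\in\mathcal G_{L+1}$, put $\lambda_f=(f'-c_-)/(c_+-c_-)\in[0,1]$ and
\begin{equation*}
  f^\eps(x)=f(0)+U^{-,\eps}(x)+\int_0^x\lambda_f\,d\bigl(U^{+,\eps}-U^{-,\eps}\bigr).
\end{equation*}
These data are trapped. Moreover,
\begin{equation}\label{eq:prepared}
  \sup_x\frac{\abs{f^\eps(x)-f(x)}}{\jap x}\to0.
\end{equation}
To see this, note that $\lambda_f$ is a uniform limit of step functions with finitely many steps. For these, \eqref{eq:weighted} applies directly. The remainder is small because $U^{+,\eps}-U^{-,\eps}$ is monotone.

Let $0<\kappa\le1$, and put $f=g+\kappa\jap x$ and $\tilde f=\tilde g-\kappa\jap x$. By \eqref{eq:prepared}, $g\le f^\eps$ and $\tilde f^\eps\le\tilde g$ for small $\eps$. Lemma~\ref{lem:comp} then gives
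\begin{equation*}
  S^\eps_sg-S^\eps_s\tilde g\le S^\eps_sf^\eps-S^\eps_s\tilde f^\eps.
\end{equation*}
By Lemma~\ref{lem:chain}(i), the two solutions on the right are trapped and conservative. So is the solution whose initial density is the maximum of theirs, and by \eqref{eq:order} its density lies above both. We may therefore apply Lemma~\ref{lem:L1}, with the stationary field $G$ of the chain. We center it at $(s_\eps,y)/\eps$, use the time interval of length $2T/\eps$, and take $R=MT/\eps$ with $M=M_r$. After multiplication by $\eps$, the right-hand side of \eqref{eq:L1} is at most $C$ times
\begin{multline*}
  \abs{f^\eps(y)-\tilde f^\eps(y)}
  +\sum_i\int\abs{\lambda_f-\lambda_{\tilde f}}\varphi_{MT}(x-y)\,d\bigl(U_i^{+,\eps}-U_i^{-,\eps}\bigr)\\
  +\frac1{MT}\int_{s_\eps}^{s_\eps+2T}\!\!\int
  \bigl(G^q\ind{G>r}\bigr)\Bigl(\frac t\eps,\frac x\eps\Bigr)\varphi_{MT}(x-y)\,dxdt.
\end{multline*}
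By \eqref{eq:weighted} and \eqref{eq:prepared}, the first two terms converge to
\begin{equation*}
  \abs{f(y)-\tilde f(y)}+N\int\abs{f'-\tilde f'}\varphi_{MT}(x-y)\,dx.
\end{equation*}
By the ergodic theorem, the third converges to a number not exceeding $CT\,\E\,G^q\ind{G>r}$. The tails in $x$ are harmless, since $\varphi_{MT}$ decays exponentially while the averages of $G^q$ over large centered squares stay bounded.

Fix $r$ so that the contribution of the third term is at most $\delta T$. Finally, let $\kappa\to0$ and exchange the roles of $g$ and $\tilde g$.
\end{proof}

We can now identify the limit for affine data.

\begin{lemma}\label{lem:affine}
There is a continuous function $\Heff\colon\R\to\R$ such that $\PP$-almost surely, for all $\theta,s\in\R$,
\begin{equation}\label{eq:affine}
  \lsup\bigl|S^\eps_s(\theta x)-\theta x+\Heff(\theta)(t-s)\bigr|=0\qquad\text{in }\{t>s\}.
\end{equation}
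\end{lemma}

\begin{proof}
Fix $\theta$ and $\delta>0$. Choose a chain $U^-\preceq U^+$ with $c(U^-)\le\theta\le c(U^+)$, and let $M$ be the constant in \eqref{eq:flux}.

\emph{Step 1: An almost narrowest pair.} Consider all chains
\begin{equation*}
  U^-\preceq V^-\preceq V^+\preceq U^+,\qquad c(V^-)\le\theta\le c(V^+),
\end{equation*}
in which $(\omega,U^-,U^+)$ has the law just chosen. One such chain is given by $V^\pm=U^\pm$. Fix one for which $c(V^+)-c(V^-)$ is within $\delta/M$ of the infimum, and call it $\mathbb Q$. Let $\ell$ be the affine function with $\ell(c(V^\pm))=j(V^\pm)$. If $c(V^-)=c(V^+)$, let $\ell$ be the constant $j(V^-)$.

Suppose that $\mathbb Q$ is extended to a chain with one more member $W$, where $V^-\preceq W\preceq V^+$. We claim that
\begin{equation}\label{eq:chord}
  \abs{j(W)-\ell(c(W))}\le4\delta.
\end{equation}
If $c(W)\le\theta$, then $(W,V^+)$ competes in the infimum, and so $c(W)-c(V^-)\le\delta/M$. By \eqref{eq:flux}, applied to the pairs $(V^-,W)$ and $(V^-,V^+)$, both $j(W)$ and $\ell(c(W))$ are within $2\delta$ of $j(V^-)$. If $c(W)>\theta$, argue in the same way with $V^+$ in place of $V^-$.

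\emph{Step 2: A linear equation on large scales.} Fix a $\mathbb Q$-typical point $\varpi=(\omega,U^-,V^-,V^+,U^+)$. The null set that we discard will not depend on $s$, on the subsequences, or on the rectangles below. Write $\theta=(1-\lambda)c(V^-)+\lambda c(V^+)$ with $\lambda\in[0,1]$, and let
\begin{equation*}
  u^\eps=S^\eps_s\bigl((1-\lambda)V^{-,\eps}+\lambda V^{+,\eps}\bigr),\qquad
  u_\eps=\eps^{-1}u^\eps(\eps\dott).
\end{equation*}
By Lemma~\ref{lem:chain}(i), $V^-\preceq u_\eps\preceq V^+$. By \eqref{eq:weighted} and Lemma~\ref{lem:comp}, for every $\kappa>0$ and all small $\eps$,
\begin{equation}\label{eq:sandwich}
  S^\eps_s(\theta x-\kappa\jap x)\le u^\eps\le S^\eps_s(\theta x+\kappa\jap x).
\end{equation}
Hence, by \eqref{eq:init} and Lemma~\ref{lem:large}(i), every sequence $\eps\to0$ has a subsequence along which $u^\eps$ converges to a Lipschitz function $u^0$ with $u^0(s,x)=\theta x$.

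Let $Q$ be a compact rectangle in $\{t>s\}$. Let $\mu_\eps$ be the law on $\Omega\times\X^5$ of $\tau_z(\varpi,u_\eps)$, where $z$ is uniformly distributed in $Q/\eps$. By the ergodic theorem, the marginals corresponding to $\varpi$ converge weakly to $\mathbb Q$.

The measures $\mu_\eps$ are tight. Indeed, there are compact sets $\mathcal C_n$ with $\mathbb Q(\mathcal C_n)>1-1/n$ on which $\sup_{\abs t\le l,\,x}\abs{V^\pm}/\jap x$ is bounded for each $l$. The fraction of $z$ with $\tau_z\varpi\in\mathcal C_n$ tends to $\mathbb Q(\mathcal C_n)$. For these $z$, the spatial increments of $\tau_zu_\eps$ lie between those of $\tau_zV^-$ and $\tau_zV^+$. Given $l$ and $\eta>0$, there is thus an $L$, independent of $z$ and $\eps$, such that
\begin{equation*}
  \abs{\tau_zu_\eps(t,x)-\tau_zu_\eps(t,y)}\le\eta+L\abs{x-y}
  \qquad\text{for }\abs t,\abs y\le l,\ x\in\R.
\end{equation*}
For small $\eps$ the function $\tau_zu_\eps$ is a solution on $[-l,\infty)$, and it vanishes at the origin. So \eqref{eq:barrier} gives boundedness and equicontinuity on $[-l,l]^2$.

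Let $\mu$ be a limit point of $\mu_\eps$, and call the last coordinate $W$. The law $\mu$ is invariant. Under $\mu$, the function $W$ is a viscosity solution on $\R^2$ and $V^-\preceq W\preceq V^+$, because both conditions are closed. The second condition supplies the linear growth, the absolute continuity and the moment bound. Almost every ergodic component of $\mu$ is therefore a chain that extends $\mathbb Q$. By \eqref{eq:chord}, the continuous functional
\begin{equation*}
  \Psi(W)=\bar W(1,0)+\ell\bigl(\bar W(0,1)\bigr)
\end{equation*}
satisfies $\abs{\int\Psi\,d\mu}\le4\delta$.

By \eqref{eq:trap}, $\abs{\Psi(\tau_zu_\eps)}$ is bounded by a fixed multiple of $1+m_z^q$. By the ergodic theorem, the averages of $m_z^q\ind{m_z>n}$ over $Q/\eps$ converge to $\E\,m^q\ind{m>n}$. Thus $\Psi$ is uniformly integrable, and $\int\Psi\,d\mu_\eps\to\int\Psi\,d\mu$ along the subsequence. On the other hand, $\int\Psi\,d\mu_\eps$ is the average over $Q$ of
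\begin{equation*}
  \frac{\bar u^\eps(t+\eps,x)-\bar u^\eps(t,x)}\eps
  +\ell\Bigl(\frac{\bar u^\eps(t,x+\eps)-\bar u^\eps(t,x)}\eps\Bigr).
\end{equation*}
Since $\ell$ is affine and $\bar u^\eps\to u^0$ locally uniformly, this converges to the average of $u^0_t+\ell(u^0_x)$ over $Q$. The rectangle is arbitrary, so
\begin{equation*}
  \abs{u^0_t+\ell(u^0_x)}\le4\delta\qquad\text{a.e.}
\end{equation*}
Integration along the characteristics of this linear equation gives
\begin{equation*}
  \abs{u^0(t,x)-\theta x+\ell(\theta)(t-s)}\le4\delta(t-s).
\end{equation*}

\emph{Step 3: Conclusion.} Apply Lemma~\ref{lem:local} to the data $\theta x$ and $\theta x\pm\kappa\jap x$, and let $\kappa\to0$ in \eqref{eq:sandwich}. This shows that $\lsup\abs{u^\eps-S^\eps_s(\theta x)}\le\delta(t-s)$. Hence, $\PP$-almost surely and for all $s$,
\begin{equation*}
  \lsup\bigl|S^\eps_s(\theta x)-\theta x+\ell(\theta)(t-s)\bigr|\le5\delta(t-s).
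\end{equation*}
It follows that the deterministic numbers $\ell(\theta)$ obtained for $\delta=1/n$ form a Cauchy sequence. Calling the limit $\Heff(\theta)$, we have \eqref{eq:affine} almost surely for all rational $\theta$.

By \eqref{eq:local}, for all $L,\delta>0$ there is an $M$ such that
\begin{equation*}
  \abs{\Heff(\theta)-\Heff(\theta')}\le CM\abs{\theta-\theta'}+\delta
\end{equation*}
for rational $\theta,\theta'\in[-L,L]$. So $\Heff$ extends continuously to $\R$. One more use of \eqref{eq:local} extends \eqref{eq:affine} to all $\theta$.
\end{proof}

\subsubsection*{Convergence}
Fix a medium for which \eqref{eq:affine} holds, and for which \eqref{eq:local} holds for all rational $L$ and $\delta$. Let $g$ be Lipschitz and $u^\eps=S^\eps_0g$. Define
\begin{equation*}
  u^*=\lsup\max_iu^\eps_i,\qquad u_*=-\lsup\max_i(-u^\eps_i).
\end{equation*}
By \eqref{eq:init}, $u^*-g$ and $u_*-g$ are bounded by a constant times $t$.

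We show that $u^*$ is a viscosity subsolution of $u_t+\Heff(u_x)=0$. Let a smooth function $\psi$ touch $u^*$ from above at $(t_0,x_0)$, where $t_0>0$. We may modify $\psi$ away from this point so that $\psi\ge u^*$ for all $x$ and all $t$ near $t_0$, and so that $\psi=L'\jap x$ for large $\abs x$, with $L'$ larger than the Lipschitz constant of $g$.

Let $s=t_0-T$ with $T$ small, and let $\theta=\psi_x(t_0,x_0)$. Then $u^\eps(s_\eps,\dott)\le\psi(s,\dott)+o(1)$ uniformly on $\R$. By Lemma~\ref{lem:comp},
\begin{equation*}
  u^\eps\le S^\eps_s\psi(s,\dott)+o(1)\qquad\text{for }t\ge s_\eps.
\end{equation*}
Use \eqref{eq:local} to compare $\psi(s,\dott)$ with $\psi(s,x_0)+\theta(x-x_0)$. The derivatives of these two functions differ by $O(T+\abs{x-x_0})$. Together with \eqref{eq:affine}, this gives
\begin{equation*}
  \psi(t_0,x_0)=u^*(t_0,x_0)\le\psi(t_0-T,x_0)-T\Heff(\theta)+O\bigl(M^2T^2\bigr)+\delta T,
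\end{equation*}
where $M$ does not depend on $T$. Divide by $T$, let $T\to0$, and then let $\delta\to0$. We get $\psi_t+\Heff(\psi_x)\le0$ at $(t_0,x_0)$. In the same way, $u_*$ is a supersolution.

The Hamiltonian $\Heff$ is continuous and depends only on the gradient, so the comparison principle \cite{CIL} gives $u^*\le u_*$. Hence all lanes of $u^\eps$ converge locally uniformly to the viscosity solution. Both equations are contractive in the supremum norm, so this extends to uniformly continuous $g$. Finally, comparison with affine functions shows that $\Heff$ obeys the bounds \eqref{eq:growth}.

We have proved our main result.

\begin{theorem}\label{thm:main}
Let $k_{ij}$ be the rates of an irreducible Markov chain on $\{1,\dots,N\}$, where $N\ge1$. Assume that the random medium $(H_1,\dots,H_N,a)$ satisfies \eqref{eq:ass}, and that its law is invariant and ergodic under the shifts in $(t,x)$.

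Then there is a deterministic continuous function $\Heff$, with
\begin{equation*}
  \Lambda^{-1}\abs p^q-\Lambda\le\Heff(p)\le\Lambda(1+\abs p^q),
\end{equation*}
such that the following holds almost surely. For every uniformly continuous $g\colon\R\to\R$, the solution of \eqref{eq:eps} with $u^\eps_i(0,\dott)=g$ satisfies
\begin{equation*}
  \lim_{\eps\to0}u^\eps_i=u\quad\text{locally uniformly in }[0,\infty)\times\R,\qquad i=1,\dots,N,
\end{equation*}
where $u$ is the unique uniformly continuous viscosity solution of
\begin{equation*}
  u_t+\Heff(u_x)=0,\qquad u(0,\dott)=g.
\end{equation*}
\end{theorem}

\subsection{An example}
By Theorem~\ref{thm:main} and \eqref{eq:well}, the equation
\begin{equation*}
  u^\eps_t+\bigl((u^\eps_x)^2-1\bigr)^2+W\Bigl(\frac t\eps,\frac x\eps\Bigr)=\eps a\,u^\eps_{xx},
  \qquad a\in\{0,1\},
\end{equation*}
homogenizes for every stationary ergodic potential $W$ that is bounded and Lipschitz, however slowly its correlations decay.

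The lower bound in \eqref{eq:growth} cannot simply be dropped. For $H=b(t,x)p$ and $a=0$, homogenization forces the integral curves of $\dot x=b(t,x)$ to have an asymptotic direction. There are stationary ergodic planar vector fields whose integral curves have none \cite{BL}.

\end{document}
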